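\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\bM}{\overline{M}}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}

\title{Chow stability of K3 surfaces of large genus}
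\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every K3 surface of sufficiently large genus, embedded by a complete linear system, is Chow stable. The Picard number is arbitrary and rational double points are allowed. More precisely, we show that the normalized Chow weights have the sharp asymptotic lower bound $1/12$. A condition on the genus is necessary: we exhibit smooth K3 surfaces of genus $13$, $16$, $19$, $22$ and $25$ which are Chow unstable, and so have no balanced embedding.
\end{abstract}

\maketitle
\tableofcontents

%==============Section 1==========================
\section{Introduction}
Let $X$ be a complex projective variety with a very ample line bundle $L$. The pair $(X,L)$ is {\it Chow stable} if the Chow form of the embedding by $|L|$ is stable in the sense of Geometric Invariant Theory (GIT). This is the condition under which the Chow variety can be used to construct moduli. It also has a metric meaning. By theorems of Zhang \cite{Zha96} and Luo \cite{Luo98}, a smooth pair $(X,L)$ is Chow polystable if and only if it has a {\it balanced embedding}, that is, $H^0(X,L)$ has a basis $(x_i)$ for which the matrix
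\[
\int_X \frac{x_i \overline{x_j}}{\sum_l |x_l|^2}\, \omega_{\rm FS}^{\dim X}
\]
is a multiple of the identity.

For curves, Chow stability is known for the natural embeddings themselves: it holds for smooth curves of genus $g \geq 1$ and degree at least $2g+1$ \cite{Mum77}. For abelian varieties it follows from the action of the theta group \cite{Kem78}. For most other varieties one first has to replace $L$ by a high power. This is the case for surfaces of general type \cite{Gie77}. It is also the case for smooth K3 surfaces, where Donaldson's theorem \cite{Don01} produces balanced embeddings by $|rL|$ from the Ricci-flat metric, with $r$ depending on $(X,L)$.

In this paper we consider a K3 surface in its own embedding
\[
X \subset \P^g, \qquad L^2=2g-2.
\]
GIT stability is known for $g=3,4,5$ when $X$ is a complete intersection \cite{Sha81, LT21}. In higher genus, Morrison \cite{Mor99} proved asymptotic Hilbert stability when $L$ generates the Picard group and $L^2 \geq 12$. This leaves out infinitely many Noether--Lefschetz divisors in each moduli space, and the question is whether the surfaces on these divisors are stable as well. We answer this question for all but finitely many $g$.

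\subsection{Main results}
By an {\it embedded K3 surface of genus $g$} we mean a pair $(X,L)$, where $X$ is a K3 surface with at worst rational double points and $L$ is a very ample line bundle with $L^2=2g-2$. We do not assume that $L$ is primitive.

\begin{thm} \label{main}
There is an integer $g_0$ such that every embedded K3 surface of genus $g \geq g_0$ is Chow stable.
\end{thm}

We deduce this from a quantitative statement. Normalize the weights of a one-parameter subgroup so that the smallest is $0$ and the largest is $1$, and let $\Chow(\lambda)$ be the resulting Chow weight, defined in \eqref{chow}. Chow stability means that $\Chow(\lambda)$ is always positive. Let $\mu_g$ be the infimum of $\Chow(\lambda)$ over all $\lambda$ and all embedded K3 surfaces of genus $g$.

\begin{thm} \label{sharp}
We have
\[
\liminf_{g \to \infty} \mu_g=\frac{1}{12}.
\]
\end{thm}

The value $1/12$ is approached by surfaces with an $E_8$ singularity and a pencil of plane cubics. The same type of surface shows that Theorem \ref{main} does not hold in every genus, even in the smooth case.

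\begin{thm} \label{unstable}
For each $g \in \{13,16,19,22,25\}$ there is a smooth embedded K3 surface of genus $g$ which is Chow unstable. In particular, it has no balanced embedding.
\end{thm}

Theorem \ref{main} has the following consequences.

\begin{cor} \label{conseq}
Let $g \geq g_0$.
\begin{enumerate}
\item Every smooth embedded K3 surface of genus $g$ has a balanced embedding in $\P^g$.
\item The $m$-th Hilbert point of an embedded K3 surface of genus $g$ is stable for all large $m$.
\item Let $f \colon \cX \to B$ be a flat projective morphism from a variety to a smooth projective curve, and let $\cL$ be a relatively ample line bundle. If the general fiber is an embedded K3 surface of genus $g$, then
\[
(g+1)\,\cL^3 \geq 6(g-1) \deg f_\ast \cL.
\]
\end{enumerate}
Moreover, there is an absolute constant $r_0$ such that $(X,rH)$ is Chow stable for every K3 surface $X$ with at worst rational double points, every ample line bundle $H$ on $X$, and every $r \geq r_0$.
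\end{cor}

Our proof is by contradiction and uses a limit $g \to \infty$. It does not give a numerical value of $g_0$, and we do not classify the unstable surfaces of smaller genus.

We describe the argument briefly. A one-parameter subgroup gives a decreasing family of linear systems $V_t \subset H^0(X,L)$ for $0 \leq t \leq 1$. The Chow weight is the integral of a defect in Clifford's inequality, minus a term which is at most $2$. Along a sequence of surfaces with bounded Chow weight, the defect is therefore bounded for most $t$. We show that this forces the base loci of the $V_t$ to lie in the fibers of an elliptic pencil of bounded degree. In that situation the negative term is at most $1$ per unit of time. An inequality for cyclic base changes of the pencil shows that the defect is at least $13/12$ on average.

\subsection{Relation to other results}
Besides the results quoted above, Farkas and Rim\'anyi \cite{FR20} proved semistability of the second Hilbert point in Picard number one. The closest recent work is that of Z.~Li \cite{Li26}. It takes up a question of Pandharipande on asymptotic Chow stability in the presence of rational double points, and treats embeddings by multiples of the polarization with no condition on the Picard number. The last assertion of Corollary \ref{conseq} is a statement of this kind, and we do not claim to improve any explicit bound on the multiple. The point of Theorem \ref{main} is that no multiple is taken.

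The use of Clifford's theorem to estimate Chow weights goes back to Mumford \cite{Mum77}, and a parallel method for slope inequalities is due to Xiao \cite{Xia87}. We express the weight through volumes of filtered linear series, as in \cite{RT07, WN12}. The surfaces of Theorem \ref{unstable} are destabilized by the order of vanishing along a curve, which is a test of the kind studied by Ross and Thomas \cite{RT07} under the name of Chow slope stability.

\subsection{Organization of the paper}
Section \ref{Pre} rewrites the Chow weight in terms of nef divisors and collects some facts on linear systems. Section \ref{Pencil} deals with the systems $V_t$ which are composed with a pencil, where Clifford's inequality fails. In Section \ref{Ell} we prove the inequality for elliptic pencils. Section \ref{Proof} contains the proof of the lower bound in Theorem \ref{sharp}, and hence of Theorem \ref{main} and Corollary \ref{conseq}. The examples are constructed in Section \ref{Ex}.

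\subsection{Conventions and remarks}
We work over $\C$. Throughout, $(X,L)$ is an embedded K3 surface of genus $g \geq 4$, $V:=H^0(X,L)$, and $Y \to X$ is the minimal resolution. A {\it model} is a smooth projective surface $Z$ with a birational morphism to $Y$. A divisor and its pullbacks are denoted by the same letter, and we pass to higher models when needed. We write $D \geq D'$ if $D-D'$ is effective. If $D$ and $D'$ are both nef, this implies $D^2 \geq D'^2$. The fractional part of a real number $x$ is $\{x\}$.

A {\it pencil} is a morphism $f \colon Z \to \P^1$ with connected fibers, and we refer to it by its fiber class $F$. Since $Y$ is not uniruled, the general fiber has positive genus. Hence $L \cdot F \geq 3$, and a line bundle with $i \geq 2$ independent sections on the general fiber has degree at least $i$. An {\it elliptic pencil} is a pencil on $Y$ itself. For standard facts on K3 surfaces and their elliptic pencils we refer to \cite{SD74} and \cite[Chapters 2 and 11]{Huy16}.

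%==============Section 2==========================
\section{Preliminaries} \label{Pre}
\subsection{The Chow weight}
A {\it filtration} $\lambda$ consists of a basis $x_0,\ldots,x_g$ of $V$ and rational weights $\lambda_0,\ldots,\lambda_g$ with $\min \lambda_i=0$ and $\max \lambda_i=1$. For $t \in [0,1]$ we set
\[
V_t:=\langle x_i \mid \lambda_i \geq t \rangle, \qquad h(t):=\dim V_t.
\]
Let $R_m^u \subset H^0(X,mL)$ be the span of the monomials of degree $m$ and weight at least $u$. For $t<1$ we put
\[
v(t):=\lim_{m \to \infty} \frac{2}{m^2} \dim R_m^{mt}.
\]
The limit is computed in Lemma \ref{nef}. We define
\begin{equation} \label{chow}
\Chow(\lambda):=\frac{g+1}{L^2}\int_0^1 v(t)\,dt-\int_0^1 h(t)\,dt.
\end{equation}
Here $\int_0^1 h=\sum \lambda_i$, and the largest total weight of a monomial basis of $H^0(X,mL)$ is $\frac{m^3}{2}\int_0^1 v+o(m^3)$. So Mumford's criterion \cite[Theorem 2.9, Proposition 2.11]{Mum77}, applied to a multiple of the weights $1-\lambda_i$, takes the following form.

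\begin{thm}[Mumford] \label{HM}
The pair $(X,L)$ is Chow stable (resp.\ semistable) if and only if $\Chow(\lambda)>0$ (resp.\ $\geq 0$) for every filtration $\lambda$.
\end{thm}

We call
\[
b(t):=\frac{v(t)}{2}+2-h(t)
\]
the {\it defect} of $\lambda$. Since $g+1=L^2/2+2$, we have
\begin{equation} \label{chowb}
\Chow(\lambda)=\int_0^1 b(t)\,dt-2\int_0^1 \Big(1-\frac{v(t)}{L^2}\Big)dt.
\end{equation}

\subsection{Nef divisors attached to a filtration}
For a prime divisor $\Gamma$ on a model, set
\[
a_\Gamma(t):=\min\{\ord_\Gamma(\sigma) \mid 0 \neq \sigma \in V_t\}.
\]
This is a non-decreasing, left continuous, integer-valued step function with $a_\Gamma(0)=0$. Let $\check a_\Gamma$ be its greatest convex minorant on $[0,1]$. It is continuous and non-decreasing, and $\check a_\Gamma(0)=0$. On a model $Z$ we put
\[
M_t:=L-\sum_{\Gamma \subset Z} a_\Gamma(t)\Gamma, \qquad P_t:=L-\sum_{\Gamma \subset Z} \check a_\Gamma(t)\Gamma.
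\]

\begin{lem} \label{nef}
On all sufficiently high models the following holds for every $t$. The system $V_t$ is a free subsystem of $|M_t|$, the divisor $P_t$ is nef, and both $M_t$ and $P_t$ are compatible with pullback. Moreover, $v(t)=P_t^2$ for $t<1$.
\end{lem}
\begin{proof}
Choose $Z$ to resolve the base loci of the finitely many systems $V_t$. Let $u_0<\dots<u_l$ be the distinct weights and put $D_i:=L-M_{u_i}$. The graph of $\check a_\Gamma$ is the lower convex hull of the points $(u_i,\ord_\Gamma D_i)$. For $i<k$ let $D_{ik}(t)$ be the affine function of $t$ with values $D_i$ at $u_i$ and $D_k$ at $u_k$. After further blow-ups, each of the $\Q$-divisors $D_j-D_{ik}(u_j)$ is either effective or anti-effective near any given point.

Fix $z \in Z$ and $t$. Choose $i<k$ with $u_i \leq t \leq u_k$ such that all the points $(u_j,\mult_z D_j)$ lie on or above the line through the $i$-th and the $k$-th of them. Then every $D_j-D_{ik}(u_j)$ is effective near $z$. Hence the inequality $\check a_\Gamma(t) \leq \ord_\Gamma D_{ik}(t)$, which holds for all $\Gamma$, is an equality when the center of $\Gamma$ contains $z$. This gives the compatibility with pullback. It also shows that $P_t$ is the sum of a convex combination of $M_{u_i}$ and $M_{u_k}$ and an effective divisor avoiding $z$. Since $z$ is arbitrary, $P_t$ is nef.

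The space $R_m^{mt}$ is the sum of the products $V_{t_1}\cdots V_{t_m}$ with $\sum t_i \geq mt$. If $t<1$ is rational and $m$ is sufficiently divisible, it is therefore a free subsystem of $|mP_t|$. It is birational, since it contains $x_i^{m-1}V$ where $\lambda_i=1$. So $\dim R_m^{mt}\sim m^2P_t^2/2$ along the multiples of such an $m$, and the other degrees are reached by multiplying by powers of $x_i$. The formula for irrational $t$ follows by monotonicity and continuity.
\end{proof}

From now on we use only such models. By construction,
\begin{equation} \label{concave}
P_0=L, \qquad P_t \geq M_t, \qquad P_{\theta t'+(1-\theta)t''} \geq \theta P_{t'}+(1-\theta)P_{t''} \quad (0 \leq \theta \leq 1).
\end{equation}
By the Hodge index theorem, $\sqrt{v}$ is concave and non-increasing. In particular,
\begin{equation} \label{vlower}
v(t) \geq (1-t)^2L^2.
\end{equation}

\subsection{Linear systems on K3 surfaces}
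We say that $V_t$ is {\it big} if the image of the associated map is a surface. In this case we put
\[
\delta(t):=\frac{M_t^2}{2}+2-h(t),
\]
so that
\begin{equation} \label{bsplit}
b(t)=\delta(t)+\frac{P_t^2-M_t^2}{2}.
\end{equation}
On $Y$ we write $L=\bM_t+G_t$, where $G_t$ is the fixed part of $V_t$. Let $m_1,m_2,\ldots \geq 1$ be the multiplicities of the remaining base points, including the infinitely near ones. Then
\begin{equation} \label{mult}
K_Z \cdot M_t=\sum m_i, \qquad \bM_t^2=M_t^2+\sum m_i^2.
\end{equation}

\begin{lem} \label{cliff}
Suppose that $V_t$ is big, and write $h=h(t)$ and $\delta=\delta(t)$.
\begin{enumerate}
\item We have $\delta \geq 0$.
\item If $V_t$ is birational and $h>2\delta+4$, then $\sum m_i \leq 6\delta$.
\item If $V_t$ is not birational and $h>3\delta+7$, then there is a pencil $F$ with $M_t \cdot F=2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $C \subset Z$ be a general member of the free system $V_t$. It is smooth and irreducible, and $V_t$ cuts out on it a series of projective dimension $r:=h-2$ and degree $2r+2\delta$.

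(1) This series is special, because $K_Z$ is effective. Now apply Clifford's theorem.

(2) We have $2r+2\delta-1=2(r-1)+(2\delta+1)$ and $2\delta+1<r-1$. Castelnuovo's bound \cite[Chapter III]{ACGH85} gives $g(C) \leq r-1+2(2\delta+1)$. Hence $K_Z \cdot M_t=2g(C)-2-M_t^2 \leq 6\delta$.

(3) The image has degree at least $r$, and $r>2\delta$. So the map has degree $2$ and its image has degree $r+\delta$. Let $\Sigma$ be a resolution of the image and $H$ the hyperplane class. We may assume that $\Sigma$ contains no $(-1)$-curve of $H$-degree zero. A general curve in $|H|$ carries a series of dimension $r$ and degree $r+\delta<2r$. This series is non-special by Clifford's theorem, so the curve has genus $\gamma \leq \delta$. Thus $H^2>4\gamma+5$.

We conclude by a classical argument (compare \cite{Har69}). Since $K_\Sigma \cdot H<0$, the surface $\Sigma$ is birationally ruled and $K_\Sigma^2 \leq 9$. Therefore
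\[
(K_\Sigma+H)^2=K_\Sigma^2+4\gamma-4-H^2<0,
\]
and $K_\Sigma+H$ is negative on some $K_\Sigma$-negative extremal ray. This ray is not spanned by a $(-1)$-curve, and $\Sigma \neq \P^2$ because $H^2>4$. So $\Sigma$ is ruled by curves of $H$-degree $1$. Pull back the ruling to a model and take the Stein factorization. Its base is $\P^1$, as $Y$ is regular. We obtain a pencil with $0<M_t \cdot F \leq 2$, and degree $1$ is impossible.
\end{proof}

\begin{lem} \label{baseline}
Let $\tau<1$. If $V_\tau$ is big, then $b \geq 0$ on $[0,\tau]$ and $\int_0^\tau b \geq \tau/2$.
\end{lem}
\begin{proof}
The first assertion follows from \eqref{bsplit} and Lemma \ref{cliff} (1). Let $t'<t''$ be consecutive weights, and let $t=\theta t'+(1-\theta)t'' \leq \tau$ with $0 \leq \theta<1$. Then $V_t=V_{t''}$. If $\delta(t)>0$, then $b(t) \geq 1/2$. Suppose that $\delta(t)=0$. Since $h(t')>h(t)$, Lemma \ref{cliff} (1) gives $M_{t'}^2 \geq M_t^2+2$. Hence $M_{t'} \cdot M_t \geq M_t^2+1$ by the Hodge index theorem. So
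\[
P_t^2 \geq (\theta M_{t'}+(1-\theta)M_t)^2 \geq M_t^2+2\theta,
\]
that is, $b(t) \geq \theta$. As $\theta$ decreases linearly from $1$ to $0$ on $(t',t'']$, in both cases $b$ has mean at least $1/2$ on $(t',\min\{t'',\tau\}]$.
\end{proof}

We need two more elementary facts. The first is a form of Diskant's inequality (see \cite{BFJ09}).

\begin{lem} \label{diskant}
Let $P \geq M$ be nef $\R$-divisors on a model, with $M^2>0$ and $P^2 \leq (1+\e)M^2$ for some $0<\e \leq 1$. Then $P \cdot F \leq (1+3\sqrt{\e})\,M \cdot F$ for every nef divisor $F$.
\end{lem}
\begin{proof}
Put $c:=1+3\sqrt{\e} \leq 4$. From $M^2 \leq M \cdot P \leq P^2$ we get
\[
(cM-P)^2 \geq \big((c-1)^2-2c\e\big)M^2>0, \qquad (cM-P)\cdot M>0.
\]
So $cM-P$ is big, and it has non-negative degree on $F$.
\end{proof}

\begin{lem} \label{fibers}
Let $E$ be an elliptic pencil, $N$ a nef divisor on $Y$, and $d:=N \cdot E>0$. If $H^0(Y,N-eE) \neq 0$ for an integer $e$, then $e \leq N^2/(2d)+d$.
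\end{lem}
\begin{proof}
Take $G \in |N-eE|$, and let $G'$ and $G''$ be its horizontal and vertical parts. Then $G \cdot G''=N \cdot G'' \geq 0$. The coefficients of $G'$ add up to at most $d$, and every irreducible curve on $Y$ has square at least $-2$. Hence $G \cdot G' \geq G'^2 \geq -2d^2$, and so $N^2-2ed=G^2 \geq -2d^2$.
\end{proof}

%==============Section 3==========================
\section{Systems composed with a pencil} \label{Pencil}
When $V_t$ is not big, the defect $b(t)$ can be negative and of the order of $g$. The aim of this section is to show that these values of $t$ can be discarded in the limit.

\subsection{Slicing along a pencil} \label{slicing}
Let $f \colon Z \to \P^1$ be a pencil with fiber class $F$, and let $\cE_t \subset f_\ast M_t$ be the subsheaf generated by $V_t$. We write
\[
\cE_t \simeq \bigoplus_i \cO(e_i(t)), \qquad e_1(t) \geq e_2(t) \geq \dots \geq 0,
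\]
and put $e_i(t):=0$ for $i>\rk \cE_t$. The functions $e_i$ are non-increasing and left continuous, and
\begin{equation} \label{hupper}
h(t) \leq \sum_i e_i(t)+\rk \cE_t.
\end{equation}
Set
\[
\Omega:=\{(t,j) \in [0,1] \times [0,\infty) \mid P_t-jF \text{ is pseudo-effective}\}.
\]
For $(t,j) \in \Omega$, let $\gamma(t,j)$ be the degree on $F$ of the positive part in the Zariski decomposition of $P_t-jF$.

\begin{lem} \label{slice}
The set $\Omega$ is convex, the function $\gamma \geq 0$ is concave, and
\[
\frac{v(t)}{2}=\int \gamma(t,j)\,dj \qquad (t<1).
\]
We have $\gamma(t,0) \geq M_t \cdot F$. If $0<j \leq e_i(t)$, then $(t,j) \in \Omega$, and if moreover $i \geq 2$, then $\gamma(t,j) \geq i$.
\end{lem}
\begin{proof}
If $N$ is nef and $P_t-jF-N$ is pseudo-effective, then $\gamma(t,j) \geq N \cdot F$ by the maximality of the positive part. Together with \eqref{concave}, this gives the convexity, the concavity, and the bound for $j=0$. On the big cone, the derivative of $\vol(P_t-jF)$ in $j$ is $-2\gamma(t,j)$ \cite[Theorem A]{BFJ09}. This gives the integral formula.

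Let $e:=e_i(t)>0$. The global sections of $\cE_t(-e)$ form a subsystem of $|M_t-eF|$ whose restriction to a general fiber has at least $i$ independent sections. Its moving part $N$ is nef, and $N \cdot F \geq i$ if $i \geq 2$. This proves the last assertion.
\end{proof}

\begin{lem} \label{four}
Suppose that $L \cdot F \geq 4$, and let $t_\ast$ be the largest $t$ with $M_t \cdot F \geq 4$. Then
\[
\int_{t_\ast}^1 b \geq \frac{L^2}{870}(1-t_\ast)^3-(1-t_\ast).
\]
\end{lem}
\begin{proof}
For $0 \leq y \leq 4$ the convex set $\{(t,j) \in \Omega \mid t \geq t_\ast,\ \gamma(t,j) \geq y\}$ contains $(t_\ast,0)$. Let $\xi_y$ be the square root of its area. By the Brunn--Minkowski inequality, $\xi_y$ is a concave, non-increasing function of $y$. For $t>t_\ast$ we have $\rk \cE_t \leq 3$. So \eqref{hupper} and Lemma \ref{slice} give
\[
\int_{t_\ast}^1 h \leq Q+3(1-t_\ast), \qquad Q:=\xi_0^2+\xi_2^2+\xi_3^2.
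\]
On the other hand, we can bound $\xi_y$ from below by linear interpolation on $[0,2]$, $[2,3]$ and $[3,4]$. This yields
\begin{align*}
\int_{t_\ast}^1 \frac{v}{2} \geq \int_0^4 \xi_y^2\,dy
&\geq \frac23(\xi_0^2+\xi_0\xi_2+\xi_2^2)+\frac13(\xi_2^2+\xi_2\xi_3+\xi_3^2)+\frac13\xi_3^2\\
&=Q+\frac13\big[\xi_0(2\xi_2-\xi_0)+\xi_3(\xi_2-\xi_3)\big].
\end{align*}
Concavity gives $\xi_2 \geq \xi_0/2$, $\xi_3 \geq \xi_0/4$ and $\xi_2-\xi_3 \geq (\xi_0-\xi_2)/2$. Hence the bracket is at least
\[
\xi_0(2\xi_2-\xi_0)+\frac{\xi_0(\xi_0-\xi_2)}{8} \geq \frac{\xi_0^2}{16} \geq \frac{Q}{48}.
\]
Thus $Q \leq \frac{144}{145}\int_{t_\ast}^1 v/2$, and so $\int_{t_\ast}^1 b \geq \frac{1}{290}\int_{t_\ast}^1 v-(1-t_\ast)$. We conclude by \eqref{vlower}.
\end{proof}

\begin{lem} \label{three}
Suppose that $L \cdot F=3$, and put $\iota(t):=e_1(t)-e_3(t)$. Then $\iota(0) \leq 10$, and for every $u \in [0,1)$,
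\[
\int_u^1 b \geq \frac16\int_u^1 \iota-(1+3\iota(u))(1-u).
\]
\end{lem}
\begin{proof}
By the Hodge index theorem, the image of $F$ on $Y$ has square at most $9/L^2<2$. So its square is zero, and $F$ is an elliptic pencil of plane cubics. Hence $\cE_0$ has rank $3$ and $\sum_i e_i(0)=g-2=L^2/2-1$. Lemma \ref{fibers} gives $e_1(0) \leq L^2/6+3$. Therefore $e_3(0) \geq L^2/6-7$ and $\iota(0) \leq 10$.

For $0<j \leq e_3(u)$, let $[u,u+w_i]$ be the set of $t \geq u$ with $e_i(t) \geq j$. The function $\gamma(\cdot,j)$ is concave and non-negative on $[u,u+w_1]$. It is at least $2$ on $[u,u+w_2]$ and at least $3$ on $[u,u+w_3]$. So its integral over $[u,u+w_1]$ is bounded from below by each of
\[
3w_3+\frac52(w_2-w_3)+(w_1-w_2) \qquad \text{and} \qquad 3w_3+\frac32(w_1-w_3).
\]
The average of these with weights $2/3$ and $1/3$ is $\frac76w_1+w_2+\frac56w_3$. Next we have
\[
\int_0^{e_3(u)} w_i\,dj=\int_u^1 \min\{e_i(t),e_3(u)\}\,dt \geq \int_u^1 e_i-\iota(u)(1-u).
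\]
By Lemma \ref{slice} we obtain
\[
\int_u^1 \frac v2 \geq \int_u^1 \Big(e_1+e_2+e_3+\frac{\iota}{6}\Big)-3\iota(u)(1-u).
\]
Now use \eqref{hupper}.
\end{proof}

\subsection{Reduction to big systems}
In the next statement, and in Section \ref{Proof}, all the objects depend on an index $k$, which we omit from the notation.

\begin{prop} \label{top}
Consider a sequence of embedded K3 surfaces with filtrations, such that $g \to \infty$ and $\int_0^1 b \leq 3$. Fix $\tau<1$. Then $V_\tau$ is big for large $k$, and
\[
\int_0^\tau b \leq \int_0^1 b+o(1).
\]
\end{prop}
\begin{proof}
If $V_1$ is big, then $b \geq 0$ and there is nothing to prove. Otherwise we choose a pencil $F$ such that $V_t$ is big exactly when $M_t \cdot F>0$. To do so, consider the largest of the systems $V_t$ which are not big. If it has at least two sections, take the pencil with which it is composed. If it has only one, take any pencil. Splitting the sequence, we may assume that one of the following cases holds for all $k$.

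\smallskip
\textbf{Case 1 ($L \cdot F \geq 4$).} Let $t_\ast$ be as in Lemma \ref{four}. Then $V_{t_\ast}$ is big, so $b \geq 0$ on $[0,t_\ast]$ and $\int_{t_\ast}^1 b \leq 3$. The lemma gives $t_\ast \to 1$ and $\int_{t_\ast}^1 b \geq -(1-t_\ast)$. Both assertions follow.

\smallskip
\textbf{Case 2 ($L \cdot F=3$).} Lemma \ref{three} with $u=0$ gives $\int_0^1 \iota \leq 204$. Fix $0<\e<1-\tau$. If $V_t$ is not big, then $\cE_t$ has rank one, so $h(t) \leq \iota(t)+1$ and $b(t) \geq v(t)/2-\iota(t)$. For the other $t$ we have $b(t) \geq 0$. If $V_{1-\e^2}$ were not big, \eqref{vlower} would give
\[
3 \geq \int_0^1 b \geq \frac{L^2\e^6}{6}-204.
\]
Hence $V_{1-\e^2}$ is big for large $k$.

The integral of $1/(1-t)$ over $[1-\e,1-\e^2]$ is $\log(1/\e)$. So this interval contains a point $u$ with $\iota(u)(1-u) \leq 204/\log(1/\e)$. By Lemma \ref{three},
\[
\int_0^\tau b \leq \int_0^u b \leq \int_0^1 b+\e+\frac{612}{\log(1/\e)}
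\]
for large $k$. Since $\e$ is arbitrarily small, this completes the proof.
\end{proof}

%==============Section 4==========================
\section{An averaged Clifford inequality for elliptic pencils} \label{Ell}
\subsection{Linear systems on elliptic surfaces}
We start with an analogue of Lemma \ref{cliff} (1) for elliptic surfaces with arbitrarily large $\chi$.

\begin{lem} \label{noether}
Let $S$ be a smooth projective surface with a genus one fibration $S \to \P^1$, not necessarily relatively minimal. Suppose that there are no multiple fibers and that $\chi:=\chi(\cO_S) \geq 2$. Let $E$ be the fiber class, and let $N$ be a divisor such that $N-(\chi-2)E$ is free and big. Then, with $d:=N \cdot E$,
\[
h^0(S,N) \leq \frac{N^2}{2}+d-\Big(\frac d2-1\Big)\chi.
\]
\end{lem}
\begin{proof}
By Kodaira's formula, $K_S \sim (\chi-2)E+R$ with $R$ effective. Let $C \in |N|$ be general, so that it is smooth and irreducible. On $C$ put $A:=R|_C$, $B:=(\chi-2)E|_C$ and $e:=\deg A$. Then $K_C \sim N|_C+B+A$. The divisor $(\chi-2)E-N$ has no $H^0$, and it has no $H^1$ by Ramanujam's vanishing theorem. Hence
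\[
h^0(C,B)=h^0(S,(\chi-2)E)=\chi-1.
\]

Set $n:=h^0(C,B+A)-h^0(C,B)$. By the Riemann--Roch theorem,
\[
h^0(C,N|_C+A)-h^0(C,N|_C)=e-n.
\]
Multiplication by a section of $N|_C-B$ with no zeros on $A$ embeds $H^0(B+A)/H^0(B)$ into $H^0(N|_C+A)/H^0(N|_C)$. Therefore $n \leq e/2$. Since $2g(C)-2=N^2+(\chi-2)d+e$, the Riemann--Roch theorem gives
\[
h^0(C,N|_C)=\frac{N^2}{2}-\frac{(\chi-2)d}{2}-\frac e2+(\chi-1+n).
\]
The lemma follows from $h^0(S,N) \leq 1+h^0(C,N|_C)$.
\end{proof}

\subsection{Averaging over a fiber}
Let $f \colon Y \to \P^1$ be an elliptic pencil with fiber class $E$, and put $d:=L \cdot E \geq 3$. Let $P=L-D$ be a nef $\R$-divisor on a model $Z$, where $D$ is vertical. Fix $q \in \P^1$, and let $E_q$ be the fiber of $Z$ over $q$, with its multiplicities. For $x \in \R$ we write
\[
\lfloor P+xE_q \rfloor:=L+\lfloor xE_q-D \rfloor, \qquad \psi(x):=\deg f_\ast \cO_Z(\lfloor P+xE_q \rfloor).
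\]
The direct image has rank $d$, and $\psi$ is a non-decreasing step function.

\begin{prop} \label{average}
We have
\[
\int_0^1 \psi(x)\,dx \leq \frac{P^2}{2}-\frac76\Big(\frac d2-1\Big).
\]
\end{prop}
\begin{proof}
Choose a coordinate $s$ on $\P^1$ which vanishes at $q$, such that the fiber of $Y$ over $s=\infty$ is smooth. For $m \geq 2$, let $S$ be a resolution of the base change of $Z$ by $s=u^m$, and let $\pi \colon S \to Z$ be the induced map. Every fiber of $Y$ has a reduced component. So local analytic sections exist everywhere, and $S$ has no multiple fibers.

We estimate $12\chi(\cO_S)$, which is the sum of the Euler numbers of the fibers of the relatively minimal model. For $Y$ this sum is $24$. Each fiber over $s \neq 0,\infty$ is repeated $m$ times. Suppose that the fiber over $q$ has type $I_n$ or $I_n^\ast$. Then its Euler number is at most $n+6$. The new fiber has Euler number at least $mn$, which is the order of the pole of the $j$-invariant. A fiber of any other type has Euler number at most $10$. In all cases,
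\begin{equation} \label{chi}
\chi(\cO_S) \geq \frac{(24-10)m}{12}=\frac{7m}{6}>2.
\end{equation}

Let $a$ be a large integer, and let $N$ be the moving part of $|\lfloor \pi^\ast(P+aE_\infty) \rfloor|$. Once the direct image of this divisor is globally generated, increasing $a$ only adds fibers to $N$. After blowing up $S$ and increasing $a$, we may therefore assume that $N$ satisfies the hypothesis of Lemma \ref{noether}. Its degree on the fibers is $d$. Since $P$ is nef, we have $N^2 \leq m(P^2+2ad)$.

Let $0 \leq i<m$, and let $\sigma$ be a section of $\lfloor P+\frac im E_q \rfloor+(a-1)E_\infty$. The divisor of $u$ is $\frac1m\pi^\ast(E_q-E_\infty)$, so $u^i\pi^\ast\sigma$ is a section of $\lfloor \pi^\ast(P+aE_\infty) \rfloor$. The subspaces obtained from different $i$ are independent. For large $a$ we thus get
\[
\sum_{i=0}^{m-1}\Big(\psi\Big(\frac im\Big)+ad\Big) \leq h^0(S,N) \leq \frac m2(P^2+2ad)+d-\frac{7m}{6}\Big(\frac d2-1\Big),
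\]
where we used Lemma \ref{noether} and \eqref{chi}. The terms containing $a$ cancel. Divide by $m$ and let $m \to \infty$.
\end{proof}

To pass from the average to the value at $x=0$, we record the jumps of $\psi$. Let $\ell(x)$ be the signed index of the stalk $f_\ast\cO_Z(\lfloor P+xE_q \rfloor)_q$ relative to $(f_\ast L)_q$, counted positively for larger lattices. Then $\psi-\ell$ is constant, and $\ell$ is non-decreasing and right continuous, with $\ell(x+1)=\ell(x)+d$. We define
\[
\theta_i(P):=-\min\{x \mid \ell(x) \geq i\}, \qquad i=1,\ldots,d,
\]
so that $\ell(x)=d+\sum_i \lfloor x+\theta_i(P) \rfloor$. These numbers depend only on the part of $D$ in the fiber $E_q$. For $c \in \R$ we have
\begin{equation} \label{mono}
P' \leq P+cE_q \text{ near } E_q \quad \Longrightarrow \quad \theta_i(P') \leq \theta_i(P)+c.
\end{equation}

\begin{cor} \label{thirteen}
Suppose that $f_\ast\cO_Z(\lfloor P \rfloor)$ is generically generated by its global sections. Then
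\[
\frac{P^2}{2}+2-h^0(Z,\lfloor P \rfloor) \geq \frac{13}{12}+\sum_{i=1}^d \Big(\{\theta_i(P)\}-\frac12\Big).
\]
\end{cor}
\begin{proof}
By the hypothesis, $h^0(Z,\lfloor P \rfloor)=\psi(0)+d$. The formula for $\ell$ gives
\[
\int_0^1 \psi=\psi(0)+\sum_i \{\theta_i(P)\}.
\]
By Proposition \ref{average}, the left-hand side of the desired inequality is at least
\[
2-d+\frac76\Big(\frac d2-1\Big)+\sum_i \{\theta_i(P)\}=1+\frac{d-2}{12}+\sum_i \Big(\{\theta_i(P)\}-\frac12\Big).
\]
Since $d \geq 3$, this proves the corollary.
\end{proof}

%==============Section 5==========================
\section{Stability in large genus} \label{Proof}
In this section we prove the lower bound in Theorem \ref{sharp}.

\begin{thm} \label{lower}
We have $\liminf_{g \to \infty}\mu_g \geq 1/12$.
\end{thm}

Suppose that this is false. Then there are a constant $c<1/12$ and a sequence of embedded K3 surfaces with filtrations, indexed by $k$, such that $g \to \infty$ and $\Chow(\lambda) \leq c$. We keep this sequence until the end of the proof. All constants below are independent of $k$.

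By \eqref{chowb} we have $\int_0^1 b \leq c+2<3$. The functions $\sqrt{v/L^2}$ are concave and lie between $1-t$ and $1$. After passing to a subsequence, $v/L^2$ therefore converges locally uniformly on $[0,1)$ to a non-increasing function $p$. By Proposition \ref{top}, for each $\tau<1$,
\begin{equation} \label{budget}
\limsup_{k \to \infty}\int_0^\tau b \leq c+2\int_0^1(1-p).
\end{equation}
In particular, for large $k$ the system $V_\tau$ is big, $b \geq 0$ on $[0,\tau]$, and
\begin{equation} \label{markov}
\big|\{t \in [0,\tau] \mid b(t)>K\}\big| \leq \frac3K \qquad \text{for all } K>0.
\end{equation}
Note also that if $t \leq \tau$ and $b(t) \leq K$, then by \eqref{bsplit} and \eqref{vlower},
\begin{equation} \label{good}
\delta(t) \leq K, \qquad P_t^2-M_t^2 \leq 2K, \qquad h(t) \geq \frac{(1-\tau)^2L^2}{2}-K.
\end{equation}
So $h(t)$ and $M_t^2$ tend to infinity uniformly for such $t$.

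Set $t_1:=\sup\{t \in [0,1) \mid p(t)=1\}$. If $t_1=1$, then Lemma \ref{baseline} and \eqref{budget} give $\tau/2 \leq c$ for all $\tau<1$, which is false. Hence $t_1<1$.

\subsection{Bounds on the base loci}

\begin{lem} \label{birational}
For each $\tau<1$, the system $V_\tau$ is birational for large $k$.
\end{lem}
\begin{proof}
Put $l:=(1-\tau)/2$ and $K:=10/l$. By \eqref{markov}, there are $t$ in the first third and $t'$ in the last third of $[\tau,\tau+l]$ with $b(t) \leq K$ and $V_{t'}$ big. If $V_\tau$ is not birational, then neither is $V_t$. For large $k$, Lemma \ref{cliff} (3) then gives a pencil $F$ with $M_t \cdot F=2$. By \eqref{good} and Lemma \ref{diskant} we have $P_t \cdot F \leq 2+o(1)$.

On the other hand, $L \cdot F \geq 3$ and $M_{t'} \cdot F \geq 2$. So \eqref{concave} gives
\[
P_t \cdot F \geq 3\Big(1-\frac{t}{t'}\Big)+\frac{2t}{t'} \geq 2+\frac l3.
\]
This is a contradiction for large $k$.
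\end{proof}

\begin{dfn}
A point $t \in [0,1)$ is $C$-regular if $V_t$ is birational, $b(t) \leq C$, the fixed part $G_t$ has at most $C$ irreducible components, and $\bM_t \cdot \Gamma \leq C$ for each component $\Gamma$ of $G_t$.
\end{dfn}

\begin{lem} \label{regular}
For each $\tau<1$ and $\e>0$ there is a constant $C$ such that, for large $k$, the points of $[0,\tau]$ which are not $C$-regular form a set of measure less than $\e$.
\end{lem}
\begin{proof}
For an irreducible curve $\Gamma \subset Y$ and $0<\eta \leq 1/2$, put
\[
T_\Gamma(\eta):=\{t \in [0,1] \mid a_\Gamma(t) \geq 1,\ a_\Gamma(t)-\check a_\Gamma(t)<\eta\}.
\]
On this set, $\check a_\Gamma(t) \in (n-\eta,n]$ for some integer $n \geq 1$. By convexity, the time that $\check a_\Gamma$ spends in $(n-\eta,n]$ is at most $\eta/(1-\eta)$ times the time that it spends in $(n-1,n-\eta]$. Summing over $n$, we get
\begin{equation} \label{round}
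|T_\Gamma(\eta)| \leq 2\eta.
\end{equation}
Let $\widetilde\Gamma$ denote the strict transform of $\Gamma$. If $V_t$ is big and $b(t) \leq K$, then
\begin{equation} \label{gain}
2K \geq P_t^2-M_t^2 \geq M_t \cdot (P_t-M_t) \geq \sum_{\Gamma \subset Y}\big(a_\Gamma(t)-\check a_\Gamma(t)\big)\,M_t \cdot \widetilde\Gamma.
\end{equation}

We first bound the number $\nu$ of components of $G_\tau$. Put $l:=(1-\tau)/2$, $K:=6/l$ and $\eta:=l/8$. By \eqref{markov}, the points of $[\tau,\tau+l]$ with $b(t) \leq K$ form a set of measure at least $l/2$. The sets $T_\Gamma(\eta)$, for the $\nu$ components $\Gamma$, have total measure at most $\nu l/4$. So one of these points $t$ lies in at most $\nu/2$ of the sets. By Lemmas \ref{birational} and \ref{cliff} (2), the system $V_t$ is resolved on a model of Picard number at most $20+6K$. The irreducible curves on this model which are orthogonal to $M_t$ are linearly independent, so there are at most $19+6K$ of them. Now \eqref{gain} gives
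\[
\frac{\nu}{2} \leq 19+6K+\frac{2K}{\eta}.
\]
Thus $\nu$ is bounded by a constant $\nu_0$.

Next choose new constants $K$ and $\eta$ with $3/K+2\nu_0\eta<\e$. For $t \leq \tau$ we have $G_t \leq G_\tau$. By \eqref{markov}, \eqref{round} and \eqref{gain}, every $t \in [0,\tau]$ outside a set of measure less than $\e$ satisfies $b(t) \leq K$ and $M_t \cdot \widetilde\Gamma \leq 2K/\eta$ for all components $\Gamma$ of $G_t$. Let $m$ be the largest multiplicity of such a curve $\Gamma$ at a point. By Lemma \ref{cliff} (2),
\[
\bM_t \cdot \Gamma \leq \frac{2K}{\eta}+6Km.
\]
Suppose that $m \geq 3$. Then $\Gamma^2=2p_a(\Gamma)-2 \geq m(m-1)-2 \geq m^2/3$, and the Hodge index theorem gives $\bM_t^2 \leq 3(2K/\eta+6K)^2$. This is impossible for large $k$. So $m \leq 2$, and $\bM_t \cdot \Gamma$ is bounded.
\end{proof}

\subsection{The elliptic pencil}

\begin{lem} \label{elliptic}
After passing to a subsequence, $Y$ has an elliptic pencil $E$ such that $d:=L \cdot E$ is independent of $k$, and such that for each $\tau<1$ the divisor $G_\tau$ is vertical for large $k$.
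\end{lem}
\begin{proof}
Fix $\tau<1$ and $C$, and let $t \leq \tau$ be $C$-regular. If $G$ is an effective divisor supported on $G_t$ with coefficients at most $13$, then $\bM_t \cdot G \leq 13C^2$. Since $\bM_t^2 \to \infty$, the Hodge index theorem shows that for large $k$,
\begin{equation} \label{nonpos}
G^2 \leq 0 \quad \text{for every such } G.
\end{equation}

Now fix $t_1<t_2<t_3<1$. By Lemma \ref{regular} there is a $C$-regular point $t \in [t_2,t_3]$ for a suitable $C$. Suppose that the intersection form on the components of $G_t$ is negative definite. Then they form a possibly empty ADE configuration of rank at most $19$. There are only finitely many of these, so $G_t^2 \leq -c_0\sum_\Gamma a_\Gamma(t)^2$ with an absolute constant $c_0>0$. Hence
\[
L^2-\bM_t^2=2\bM_t \cdot G_t+G_t^2 \leq \sum_{\Gamma \subset G_t}\big(2Ca_\Gamma(t)-c_0a_\Gamma(t)^2\big)
\]
is bounded from above. But \eqref{mult} and Lemma \ref{cliff} (2) give $\bM_t^2 \leq v(t_2)+36C^2$. This contradicts $p(t_2)<1$.

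So the form is not negative definite. Then $G_t$ contains an irreducible curve of non-negative square, or two $(-2)$-curves with intersection number at least $2$, or an extended Dynkin configuration of $(-2)$-curves. Using \eqref{nonpos}, in each case we obtain a non-zero nef effective divisor $E'$ supported on $G_t$, with $E'^2=0$ and with coefficients at most $6$. Its class is a multiple of an elliptic pencil $E$ \cite[Chapter 2, Proposition 3.10]{Huy16}.

Given $\tau \in [t_3,1)$, choose a $C'$-regular point $t' \in [\tau,(1+\tau)/2]$ for a suitable $C'$. Then $G_{t'} \geq G_\tau \geq G_t$. A horizontal component $\Gamma$ of $G_{t'}$ would satisfy $(2E'+\Gamma)^2>0$, contrary to \eqref{nonpos} at $t'$. So $G_\tau$ is vertical for large $k$. Finally, $L \cdot E=\bM_t \cdot E \leq 6C^2$, so $d$ is constant along a subsequence.
\end{proof}

The exceptional curves of $Z \to Y$ are vertical, and $0 \leq \check a_\Gamma \leq a_\Gamma$. So $L-P_t$ is vertical for $t \leq \tau$ and large $k$. For $t',t'' \leq \tau$ we then have $(P_{t'}-P_{t''})^2 \leq 0$, and by \eqref{concave},
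\[
v\Big(\frac{t'+t''}{2}\Big) \geq \Big(\frac{P_{t'}+P_{t''}}{2}\Big)^2 \geq \frac{v(t')+v(t'')}{2}.
\]
Thus $p$ is concave on $[0,1)$. Since $p \geq 0$ and $p(t_1)=1$, we get $2\int_0^1(1-p) \leq 1-t_1$. So \eqref{budget} becomes
\begin{equation} \label{budgetb}
\limsup_{k \to \infty}\int_0^\tau b \leq c+1-t_1 \qquad (\tau<1).
\end{equation}

We show next that the base locus in a fiber is almost a multiple of that fiber. For $q \in \P^1$ and a component $\Gamma$ of the fiber $E_q$ on $Z$, put
\[
n_\Gamma(t):=\frac{a_\Gamma(t)}{\ord_\Gamma E_q}, \qquad n_q(t):=\min_{\Gamma \subset E_q} n_\Gamma(t).
\]
Let $\check n_\Gamma$ and $\check n_q$ be the greatest convex minorants of these functions. Since $L-n_q(t)E_q \geq M_t$, we have $0 \leq n_q \leq L^2/d$. We use the notation of Section \ref{slicing} for the pencil $E$.

\begin{lem} \label{thin}
Let $0<\e<1/2$. There is a constant $C_\e$ such that, for large $k$ and all $t \leq 1-2\e$, the sheaf $\cE_t$ has rank $d$ and
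\[
\check n_q(t) \leq \check n_\Gamma(t) \leq \check n_q(t+2\e)+C_\e
\]
for all $q \in \P^1$ and all components $\Gamma$ of $E_q$.
\end{lem}
\begin{proof}
Take $C$ from Lemma \ref{regular} with $\tau=1-\e$, and first let $t \leq 1-\e$ be $C$-regular. By \eqref{mult} and Lemma \ref{cliff} (2),
\[
h^0(Y,\bM_t)-h(t)=\frac{\bM_t^2}{2}+2-h(t) \leq C+18C^2=:C_1.
\]
By \eqref{hupper} and Lemma \ref{fibers},
\[
h(t) \leq \rk \cE_t \cdot \Big(\frac{\bM_t^2}{2d}+d+1\Big).
\]
Since $\bM_t^2 \to \infty$, these two inequalities force $\rk \cE_t=d$ for large $k$. So neither $\cE_t$ nor $f_\ast\bM_t$ has $H^1$, and $\cE_t$ has colength at most $C_1$ in $f_\ast\bM_t$. The complete system $|\bM_t|$ has no fixed part, so it is free \cite[Corollary 3.2]{SD74}. Hence, for each component $\Gamma$ of $E_q$ on $Z$,
\[
\ord_\Gamma G_t \leq a_\Gamma(t) \leq \ord_\Gamma G_t+C_1\ord_\Gamma E_q.
\]

If $\Theta$ is a component of the fiber of $Y$ over $q$, then $L \cdot \Theta$ and $\bM_t \cdot \Theta$ both lie in $[0,d]$. So $|G_t \cdot \Theta| \leq d$. The kernel of the intersection form on this fiber is spanned by $E_q$, and only finitely many types of fibers occur on K3 surfaces. Since $G_t$ is vertical, there are therefore a constant $C_2$ and a real number $y$ such that
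\[
(y-C_2)E_q \leq G_t \leq (y+C_2)E_q \quad \text{near } E_q.
\]
It follows that $n_\Gamma(t) \leq n_q(t)+C_\e$ with $C_\e:=C_1+2C_2$.

Now let $t \leq 1-2\e$ be arbitrary. The interval $[t,t+\e]$ contains a $C$-regular point. By monotonicity, $\rk \cE_t=d$ and $n_\Gamma(t) \leq n_q(t+2\e)+C_\e$. Thus the convex function $\check n_\Gamma(\max\{t-2\e,0\})-C_\e$ on $[0,1]$ lies below $n_q$, and hence below $\check n_q$. This is the second inequality. The first follows from $n_q \leq n_\Gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{lower}]
Fix $t_1<t_0<\tau<1$. We first find a fiber in which the base locus grows at a rate comparable to $L^2$. Choose $\e>0$ with $t:=t_0-2\e>t_1$. Consider a regular point later than $t$, and apply Lemma \ref{cliff} (2) there. We see that the base locus of $V_t$ meets only a bounded number of fibers $E_q$. Summing over these fibers, Lemma \ref{thin} gives
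\[
L^2-v(t)=(L+P_t)\cdot(L-P_t) \leq 2d\sum_q\big(\check n_q(t_0)+C_\e\big).
\]
Since $p(t)<1$, we can choose $q$, depending on $k$, such that $\check n_q(t_0)/L^2$ is bounded below by a positive constant.

After passing to a subsequence, the bounded convex functions $\check n_q/L^2$ converge pointwise on $[0,1)$ to a convex function $\alpha$, with $\alpha(0)=0$ and $\alpha(t_0)>0$. The one-sided derivatives $\alpha'_\pm$ are finite and positive on $[t_0,\tau]$. Since $\alpha$ is continuous on $(0,1)$, Lemma \ref{thin} shows that $\check n_\Gamma/L^2 \to \alpha$ at each point of $(0,1)$, uniformly in the component $\Gamma$ of $E_q$.

For large $k$ and $t \leq \tau$, Corollary \ref{thirteen} applies to $P_t$. Indeed, $\lfloor P_t \rfloor \geq M_t$ and $\cE_t$ has rank $d$. Writing $\theta_i(t):=\theta_i(P_t)$, we obtain
\begin{equation} \label{pointwise}
b(t) \geq \frac{13}{12}+\sum_{i=1}^d\Big(\{\theta_i(t)\}-\frac12\Big).
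\end{equation}

It remains to average the fractional parts. Let $J=[t',t''] \subset [t_0,\tau]$, and take numbers $0<\kappa<\alpha'_-(t')$ and $\kappa'>\alpha'_+(t'')$. By convexity, for large $k$ the slopes on $J$ of all the functions $\check n_\Gamma$ with $\Gamma \subset E_q$ lie in $[\kappa L^2,\kappa'L^2]$. By \eqref{mono}, each $\theta_i$ is then Lipschitz on $J$, and $\kappa L^2 \leq -\theta_i' \leq \kappa'L^2$ almost everywhere. Therefore
\[
\int_J\{\theta_i(t)\}\,dt \geq \frac{1}{\kappa'L^2}\int_{\theta_i(t'')}^{\theta_i(t')}\{y\}\,dy \geq \frac{\kappa L^2|J|-1}{2\kappa'L^2},
\]
and so
\[
\liminf_{k \to \infty}\int_J\{\theta_i(t)\}\,dt \geq \frac{|J|}{2}\cdot\frac{\alpha'_-(t')}{\alpha'_+(t'')}.
\]
We sum this over a partition of $[t_0,\tau]$ and let the mesh tend to zero. The derivative of $\alpha$ is positive and monotone, hence continuous outside a countable set. It follows that
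\[
\liminf_{k \to \infty}\int_{t_0}^\tau\{\theta_i(t)\}\,dt \geq \frac{\tau-t_0}{2}.
\]
Combining this with \eqref{pointwise}, Lemma \ref{baseline} and \eqref{budgetb}, we get
\[
\frac{t_0}{2}+\frac{13}{12}(\tau-t_0) \leq c+1-t_1.
\]
Let $t_0 \to t_1$ and $\tau \to 1$. Then
\[
c \geq \frac{t_1}{2}+\frac{1-t_1}{12} \geq \frac{1}{12},
\]
which contradicts the choice of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{lower} we have $\mu_g>0$ for all large $g$. Now apply Theorem \ref{HM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conseq}]
Part (1) follows from the theorem of Zhang and Luo recalled in the introduction. Chow stability implies stability of the $m$-th Hilbert point for large $m$ \cite{Fog69}, which gives (2). Part (3) is the inequality of Cornalba and Harris \cite[Theorem 1.1]{CH88}. For a family of surfaces whose general fiber is Hilbert stable, it reads
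\[
\rk(f_\ast\cL)\,\cL^3 \geq 3L^2\deg f_\ast\cL.
\]
Finally, $rH$ is very ample for $r \geq 3$ \cite{SD74}, and $(X,rH)$ has genus at least $r^2+1$. So we may take $r_0=\max\{3,\sqrt{g_0}\}$.
\end{proof}

%==============Section 6==========================
\section{Weierstrass models} \label{Ex}
Let $X$ be a K3 surface given by a Weierstrass equation
\[
y^2=x^3+A(s)x+B(s), \qquad \deg A \leq 8, \quad \deg B \leq 12,
\]
with zero section $\sigma$ and fiber class $E$. For an integer $a \geq 7$ put $L:=3\sigma+aE$. This is the restriction of the tautological bundle of the scroll $\P(\cO(a) \oplus \cO(a-4) \oplus \cO(a-6))$, so it is very ample. We have $L^2=6a-18$ and $g=3a-8$. The space $V$ has the basis
\begin{equation} \label{basis}
s^i \ \ (0 \leq i \leq a), \qquad s^ix \ \ (0 \leq i \leq a-4), \qquad s^iy \ \ (0 \leq i \leq a-6).
\end{equation}
Let $\Gamma$ be an irreducible curve on $Y$. Let $T$ be the largest order of vanishing along $\Gamma$ of the sections \eqref{basis}, and let $W$ be the sum of these orders. Dividing the orders by $T$ defines a filtration $\lambda$ with $v(t) \leq \vol(L-Tt\Gamma)$. Hence
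\begin{equation} \label{test}
\Chow(\lambda) \leq \frac1T\bigg(\frac{3a-7}{6a-18}\int_0^T \vol(L-u\Gamma)\,du-W\bigg).
\end{equation}

\subsection{Unstable surfaces}

\begin{proof}[Proof of Theorem \ref{unstable}]
Take $A$ and $B$ general, so that $X$ is smooth, and let $\Gamma=\sigma$. The three groups of sections in \eqref{basis} vanish along $\sigma$ to the orders $3$, $1$ and $0$. So $T=3$ and $W=3(a+1)+(a-3)=4a$. For $0 \leq u \leq 3$ the divisor $L-u\sigma$ is nef, and
\[
\int_0^3(L-u\sigma)^2\,du=\int_0^3\big(2a(3-u)-2(3-u)^2\big)\,du=9a-18.
\]
By \eqref{test},
\[
\Chow(\lambda) \leq \frac{a^2-15a+42}{6(a-3)}.
\]
This is negative for $a=7,8,9,10,11$, that is, for $g=13,16,19,22,25$.
\end{proof}

\begin{rem}
For $a=9$ we have $L=3H$, where $H=\sigma+3E$ is ample. So the constant $r_0$ in Corollary \ref{conseq} cannot be $3$, even for smooth surfaces.
\end{rem}

\subsection{Sharpness of the constant}

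\begin{proof}[Proof of Theorem \ref{sharp}]
By Theorem \ref{lower}, it suffices to find filtrations with $\Chow(\lambda) \leq 1/12+o(1)$ as $a \to \infty$. Take
\[
y^2=x^3+s^5(s^7-1).
\]
This surface has an $E_8$ singularity at $s=x=y=0$, and the fiber $E_0$ of $Y$ over $s=0$ has type $II^\ast$. Let $\Gamma$ be its component of multiplicity $6$. The functions $s$, $x$, $y$ vanish along $\Gamma$ to the orders $6$, $10$, $15$. So $T=6a$ and
\[
W=3a(a+1)+(a-3)(3a-2)+(a-5)(3a-3)=9a^2-26a+21.
\]

Let $\omega$ be the divisor supported on the $E_8$ configuration with $\omega \cdot \Gamma=-1$ and with degree zero on the other seven curves. Its coefficients are $6,12,18,24$ on the long arm, $30$ on $\Gamma$, and $20,10$ and $15$ on the two short arms. Thus $\omega^2=-30$, and $\omega$ has degree $6$ on the remaining component of $E_0$. For $15 \leq u \leq 6a-21$ set
\[
N_u:=L-\frac{\omega}{2}-\frac{u-15}{6}E_0.
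\]
This class is represented by an effective divisor supported on $\sigma \cup E_0$. It has degree $1/2$ on $\Gamma$, degree zero on the other components of $E_0$, and non-negative degree on $\sigma$. So it is nef. The difference $L-u\Gamma-N_u$ is effective and is supported on the components of $E_0$ other than $\Gamma$. Hence $N_u$ is the positive part of $L-u\Gamma$, and
\[
\vol(L-u\Gamma)=N_u^2=6a-\frac{21}{2}-u.
\]
By the monotonicity of the volume, the same formula holds up to a bounded error on $[0,15]$ and on $[6a-21,6a]$. Therefore
\[
\int_0^{6a}\vol(L-u\Gamma)\,du=18a^2-63a+O(1).
\]
Since $\frac{3a-7}{6a-18}=\frac12+\frac{1}{3a-9}$, the inequality \eqref{test} gives
\[
\Chow(\lambda) \leq \frac{1}{6a}\Big(9a^2-\frac{51}{2}a-(9a^2-26a)+O(1)\Big)=\frac{1}{12}+O\Big(\frac1a\Big).
\]
This completes the proof.
\end{proof}

%==============References==========================
\end{document}
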